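\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Cin}{\mathcal C_{\rm in}}
\newcommand{\Cex}{\mathcal C_{\rm ex}}
\newcommand{\nm}[1]{\big\|#1\big\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Global nonlinear stability of a uniform magnetic field for the 3D ideal relativistic MHD with the stiff equation of state}
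\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ideal relativistic magnetohydrodynamics in three space dimensions with the stiff equation of state. This hyperbolic system has no dissipation. It carries fast waves, which disperse, and Alfv\'en waves, which do not. We prove that a plasma at rest in a uniform nonzero magnetic field of any strength is globally nonlinearly stable under small, smooth, compactly supported perturbations. Neither symmetry nor irrotationality is assumed. The total pressure converges at the rate $1/t$, and the solution separates into two exact Alfv\'en waves. The proof couples weighted energy estimates for the two Alfv\'en families with a semilinear wave equation for the total pressure.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Presentation of the problem}

Ideal relativistic magnetohydrodynamics (MHD) describes perfectly conducting matter in neutron stars, accretion flows and jets. We work in Minkowski space $\R^{1+3}$ with metric $g={\rm diag}(-1,1,1,1)$ and coordinates $(t,x)$, and we write $r=|x|$. The equations are
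\begin{equation}\label{MHD}
\begin{cases}
\p_\beta T^{\alpha\beta}=0,\quad T^{\alpha\beta}=(\varrho+p+|b|^2)u^\alpha u^\beta+(p+\frac12|b|^2)g^{\alpha\beta}-b^\alpha b^\beta,\\
\p_\beta(u^\alpha b^\beta-b^\alpha u^\beta)=0,\qquad u\cdot u=-1,\quad u\cdot b=0.
\end{cases}
\end{equation}
Here $u=(u^0,\vec u)$ is the future directed four-velocity, $b=(b^0,\vec b)$ is the magnetic four-vector, $\varrho$ is the energy density and $p$ is the pressure. The magnetic field in the laboratory frame is $B=u^0\vec b-b^0\vec u$. It satisfies $\dv B=0$.

We close the system with the stiff equation of state
\begin{equation}\label{EOS}
p=\varrho>0,
\end{equation}
for which sound travels at the speed of light. The hard phase law $p=\varrho-\varrho_0$ of \cite{Ch95} reduces to \eqref{EOS} by adding $\varrho_0/2$ to $p$.

Fix $\bar p>0$ and $\bar B>0$. The constant state $(p,\vec u,B)=(\bar p,0,\bar Be_3)$ solves \eqref{MHD}--\eqref{EOS}. Its Alfv\'en speed is
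\[
c=\bar B\,(2\bar p+\bar B^2)^{-1/2}\in(0,1).
\]
We prescribe smooth data $(p_0,\vec u_0,B_0)$ at time $t=2$ such that
\begin{equation}\label{data}
\dv B_0=0,\qquad (p_0,\vec u_0,B_0)=(\bar p,0,\bar Be_3)\quad\text{for } r\ge1 .
\end{equation}
The linearized flow consists of a fast wave, which spreads along the light cone, and two families of waves which are translated with velocities $\pm ce_3$ and never decay. We call the latter Alfv\'en waves; under \eqref{EOS} they include the slow waves. We show that small perturbations remain smooth and small for all time.

\subsection{Review of the closely related works}

For ideal \emph{incompressible} MHD, Bardos, Sulem and Sulem \cite{BSS} proved that a uniform magnetic field is globally stable. Energy proofs, which also allow diffusion, were given by Cai and Lei \cite{CL}, He, Xu and Yu \cite{HXY} and Wei and Zhang \cite{WZ}; see also Jiang, Ren and Zhou \cite{JRZ}. Two dimensional free boundaries were treated by Cai and Lei \cite{CL24} and by Cai \cite{Cai}. In all these works the pressure solves an elliptic equation and there are no sound waves.

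For \emph{compressible} MHD near a uniform field, the global results known to us use dissipation. Recent examples are Qiao, Wu, Xu and Zhai \cite{QWXZ}, with velocity damping, and Li, Li, Wu and Xu \cite{LLWX}, with viscosity. Without dissipation one expects shocks for a general equation of state, as Christodoulou \cite{Ch07} proved for the relativistic Euler equations.

The theory of \eqref{MHD} has been local in time. We refer to Lichnerowicz \cite{Li}, Anile \cite{An}, Freist\"uhler and Trakhinin \cite{FT}, and Secchi, Trakhinin and Wang \cite{STW}. The special role of \eqref{EOS}, which Lichnerowicz calls the relativistic incompressible case, and the linear degeneracy of its waves are classical \cite{Li,An}. Exact three dimensional Alfv\'en wave packets were found by Mallet and Chandran \cite{MC}.

The global existence theorems under the null condition of Christodoulou \cite{Ch86}, Klainerman \cite{Kl} and Sideris and Tu \cite{ST} require every mode to disperse. Anderson and Zbarsky \cite{AZ} allow a prescribed plane wave as the background of a semilinear system. In our problem the non-decaying waves are among the unknowns, and the system is quasilinear.

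To our knowledge, the global stability of a uniform magnetic field has been open for ideal MHD with sound waves, relativistic or not. We settle it for \eqref{MHD}--\eqref{EOS}.

\subsection{Els\"asser variables}

We use a normalized form of the relativistic Els\"asser variables of \cite{CFT}. Set
\[
H=(2p+|b|^2)^{1/2},\qquad P=\log(H/\bar H),\qquad \gamma=H/\sqrt{2p},\qquad n_\pm=\gamma\,(u\pm b/H),
\]
where a bar denotes the value at the constant state. Thus $H^2/2$ is the total pressure. The vectors $n_\pm$ are future directed, and
\[
n_\pm\cdot n_\pm=-1,\qquad n_+\cdot n_-=1-2\gamma^2,\qquad n_++n_-=2\gamma u,\qquad u\cdot n_\pm=-\gamma .
\]
These relations recover $(p,u,b)$ from $(n_+,n_-,P)$. Define
\[
M_\pm^{\beta\alpha}=\gamma^2g^{\beta\alpha}+\gamma u^\beta n_\pm^\alpha,\qquad (M_\pm\xi)^\beta=M_\pm^{\beta\alpha}\xi_\alpha .
\]
For every covector $\xi$ we have
\begin{equation}\label{Mxi}
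n_\pm\cdot M_\pm\xi=0,\qquad M_\pm\xi\cdot M_\pm\xi=\gamma^4\,\xi\cdot\xi+\gamma^2(n_+\cdot\xi)(n_-\cdot\xi).
\end{equation}
By \eqref{EOS}, $T=\frac12H^2\{\gamma^{-2}(n_+\otimes n_-+n_-\otimes n_+)+g\}$. Also $b\otimes u-u\otimes b=\frac12H\gamma^{-2}(n_+\otimes n_--n_-\otimes n_+)$. The product rule gives
\begin{equation}\label{split}
\gamma^2H^{-2}\p_\beta T^{\alpha\beta}\pm\gamma^2H^{-1}\p_\beta(b^\alpha u^\beta-u^\alpha b^\beta)=E_\pm^\alpha+K_\mp n_\pm^\alpha,
\end{equation}
where
\[
E_\pm=n_\mp\cdot\p\, n_\pm+M_\pm\p P,\qquad K_\pm=\gamma^2\p_\alpha(\gamma^{-2}n_\pm^\alpha)+\tfrac32n_\pm\cdot\p P-\tfrac12n_\mp\cdot\p P .
\]
Since $E_\pm\perp n_\pm$, the system is equivalent to $E_\pm=0$, $K_\pm=0$. We substitute $\gamma^2=(1-n_+\cdot n_-)/2$ in $K_\pm$ and use $E_\mp=0$ to eliminate $n_\pm\cdot\p\,n_\mp$. The result is
\begin{align}
n_\mp^\alpha\p_\alpha n_\pm^\beta+M_\pm^{\beta\alpha}\p_\alpha P&=0,\label{E}\\
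\gamma^2K_\pm=M_\pm^{\beta\alpha}\p_\alpha n_{\pm\beta}+\gamma^2n_\pm^\alpha\p_\alpha P&=0.\label{D}
\end{align}
At the constant state $\bar n_\pm=\bar\gamma(1,\pm ce_3)$. Let $\La_\pm\in\R^3$ be the spatial part of $n_\pm-\bar n_\pm$. Our unknown is
\[
U=(\La_+,\La_-,P)\in\R^7 .
\]
The map $(p,\vec u,B)\mapsto U$ is a diffeomorphism, and it sends the constant state to $0$.

\subsection{Main theorem}

Write $\langle y\rangle=(1+|y|^2)^{1/2}$.

\begin{thm}\label{main}
Let $\bar p>0$ and $\bar B>0$. There are $\ep_0>0$ and $C>0$ with the following property. Suppose that the smooth data satisfy \eqref{data} and
\[
\ep:=\|(p_0-\bar p,\ \vec u_0,\ B_0-\bar Be_3)\|_{H^{17}(\R^3)}\le\ep_0 .
\]
Then \eqref{MHD}--\eqref{EOS} has a unique smooth solution on $[2,\infty)\times\R^3$. It satisfies $\|U(t)\|_{H^{12}}\le C\ep$ for all $t\ge2$, and for $|\alpha|\le8$,
\begin{equation}\label{decay}
|\p^\alpha P|\le\frac{C\ep}{t\,\langle t-r\rangle^{1/4}},\qquad
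|\p^\alpha\La_\pm|\le\frac{C\ep}{\langle x\pm cte_3\rangle^{5/4}}+\frac{C\ep}{t\,\langle t-r\rangle^{3/4}} .
\end{equation}
Moreover, there are profiles $\La_\pm^\infty\in C^7(\R^3)$ with $|\La^\infty_\pm(y)|\le C\ep\langle y\rangle^{-5/4}$ such that
\begin{equation}\label{scat}
\|\La_\pm(t,\cdot)-\La_\pm^\infty(\cdot\pm cte_3)\|_{C^7(\R^3)}\le C\ep\,t^{-1/4}.
\end{equation}
Each of $(\La_+^\infty(x+cte_3),0,0)$ and $(0,\La_-^\infty(x-cte_3),0)$ is an exact solution of the nonlinear system.
\end{thm}

\begin{rem}
The field may be weak or strong compared with the pressure, but it must not vanish. The proof uses $0<c<1$, and $\ep_0$ depends on $\bar p$ and $\bar B$. By scaling, the unit ball in \eqref{data} may be replaced by any ball.
\end{rem}

\begin{rem}
We use the compact support of the perturbation, and we have not optimized the regularity or the decay exponents. Nothing is claimed for other equations of state.
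\end{rem}

\subsection{Main ideas}

We start from the scheme of Cai \cite{Cai}, which develops those of \cite{CL,HXY,CL24}. There each Alfv\'en family is measured with a weight of power $2\mu>1$ that travels with it. Alinhac's ghost weight \cite{Al} adds a space-time estimate of power $-\mu$ around the opposite family. The quasilinear transport stays on the left hand side, and every remaining term pairs the two families. Such terms are square integrable in space-time with the mixed weight of powers $2\mu$ and $\mu$. The pressure gains one derivative and obeys the same mixed estimate. Lemma \ref{nonlin}(i) and Section \ref{sec:vort} are our versions of this scheme.

Here the pressure is not elliptic. Under \eqref{EOS}, however, it solves a \emph{semilinear} wave equation for the Minkowski metric, and the source again pairs the two families. So it still gains one derivative. This leads to a system of wave, transport and div-curl equations, in the spirit of Disconzi and Speck \cite{DS}. Three further difficulties arise.

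First, the mixed estimate for the pressure has no room for a loss of derivatives or of decay. We obtain it from local energy decay around the two moving Alfv\'en packets and from Huygens' principle. Second, the Lorentz vector fields are needed for the decay of the fast wave, but each of them costs a factor $t$ on an Alfv\'en packet. We cut them off and control the commutators by the scaling field. Third, the weight of the fast wave is not a Muckenhoupt weight, so the weighted div-curl estimate is not available for it. We subtract the radiative part of $\La_\pm$ before using that estimate.

Section \ref{sec:eq} derives the equations and sets up the continuity argument. Section \ref{sec:prel} collects weighted inequalities. The pressure, the vorticities and the Els\"asser variables are estimated in Sections \ref{sec:pres}, \ref{sec:vort} and \ref{sec:els}. Section \ref{sec:loc} contains the local theory.

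\section{Equations for the pressure and the vorticities, null condition and energy estimate ansatz}\label{sec:eq}

We write $\p=(\p_t,\nabla)$, $\Box=-\p_t^2+\Delta$ and $\hat x=x/r$. Implicit constants depend only on $\bar p$ and $\bar B$. By Section \ref{sec:loc}, $U$ is supported in
\[
\cC=\{t\ge2,\ r\le t-1\},
\]
and pointwise statements refer to this set. Fix $c<c_0<c_1<c_2<c_3<c_4<1$ and put
\[
\Cin=\cC\cap\{r\le c_4t\},\qquad \Cex=\cC\cap\{r\ge c_3t\}.
\]
Let $\chi$ be a smooth nondecreasing function of $r/t$, equal to $0$ for $r\le c_1t$ and to $1$ for $r\ge c_2t$. The letter $h$ denotes smooth functions of $x/t$, which may change from line to line.

Let $S=t\p_t+x\cdot\nabla$, and let $Z$ denote any of the fields $Z_{\alpha\beta}=x_\alpha\p_\beta-x_\beta\p_\alpha$, where $x_0=-t$. Put
\[
\Gamma^I=(\chi Z_1)\cdots(\chi Z_j)S^i\p^\alpha,\qquad D^I=Z_1\cdots Z_jS^i\p^\alpha,\qquad |f|_m=\sum_{|I|\le m}|\Gamma^If|,
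\]
with $|I|=j+i+|\alpha|$ and $j(I)=j$. We have $[S,\chi Z]=0$, $[\p,S]=\p$ and $[\p,\chi Z]=\sum h\p$. Also $\Gamma^I-\chi^{j(I)}D^I$ is a sum of terms $h\chi^{j(I')}D^{I'}$ with $j(I')<j(I)$ and $|I'|<|I|$. Hence
\begin{equation}\label{equiv}
|f|_m\sim\sum_{|I|\le m}\chi^{j(I)}|D^If|,\qquad |\p f|_m\sim\sum_{|I|\le m}|\p\Gamma^If| .
\end{equation}
Let $\cZ f$ be the collection of $f$, $Sf$ and all $Zf$. Let $\xi=d(t-r)$, and let $\bar\p_\alpha=\p_\alpha-\xi_\alpha\p_t$ be the derivatives tangent to the light cones. We have
\[
(r^2-t^2)\p_\alpha=x_\alpha S+x^\beta Z_{\beta\alpha},\qquad \bar\p_0=0,\qquad t\bar\p_i=Z_{i0}+\hat x_i(t-r)\p_t .
\]
It follows that
\begin{equation}\label{vf}
\langle t-r\rangle|\p f|_m\ls|\cZ f|_m,
\end{equation}
and that $(1-\chi)\p$ and $\chi\bar\p$ are sums of terms $t^{-1}hS$ and $t^{-1}hZ$.

\subsection{Evolution equations of the pressure and the vorticities}

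Regard $u$ and $n_\pm$ as one-forms and define
\[
\omega_\pm=u\wedge dn_\pm,\qquad L_\pm=\frac{n_\mp\cdot\p}{n_\mp^0}=\p_t\mp c\p_3+a_\pm\cdot\nabla,\qquad V_\pm=(\La_\pm,P).
\]
Derivatives act on the Cartesian components of $\omega_\pm$. The vector $a_\pm$ is a smooth function of $\La_\mp$ that vanishes at $0$.

\begin{lem}\label{eqs}
Every smooth solution satisfies
\begin{equation}\label{WT}
\Box P=Q_0,\qquad L_\pm\omega_\pm=Q_\pm .
\end{equation}
Each $Q\in\{Q_0,Q_+,Q_-\}$ has the form $q(U)[\p V_+,\p V_-]$, where $q(U)$ is a bilinear form depending smoothly on $U$.
\end{lem}

\begin{proof}
Write $\equiv$ for equality modulo expressions of this form. Since $P$ belongs to both $V_+$ and $V_-$, we have $\p U\,\p P\equiv0$. By \eqref{E}, $n_-\cdot\p U$ is a combination of $\p V_-$, so $(n_-\cdot\p U)\,\p V_+\equiv0$. Also $[n_-\cdot\p,\p]n_+\equiv0$. Apply $n_-\cdot\p$ to \eqref{D} with the sign $+$. By \eqref{E} and \eqref{Mxi},
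\[
0\equiv-g_{\beta\sigma}M_+^{\beta\alpha}M_+^{\sigma\lambda}\p_\alpha\p_\lambda P+\gamma^2n_+^\alpha n_-^\lambda\p_\alpha\p_\lambda P=-\gamma^4\Box P .
\]
In the same way,
\[
n_-\cdot\p\,\omega_+\equiv u\wedge d(n_-\cdot\p\,n_+)=-u\wedge d\big(\gamma^2dP+\gamma(n_+\cdot\p P)u\big)\equiv0,
\]
because $ddP=0$ and $u\wedge u=0$. The equation for $\omega_-$ is symmetric.
\end{proof}

We also need a first order system that recovers $\p\La_\pm$. Put $\dv_cf=\dv f-c^2\p_3f^3$ and
\[
\cA_\pm f=\big((\p_t\mp c\p_3)f,\ \dv_cf,\ \curl f\big),\qquad \cB_\pm P=\bar\gamma\big(\nabla P,\ (\p_t\pm c\p_3)P,\ 0\big).
\]
We freeze the coefficients at $U=0$ in the spatial part of \eqref{E}, in \eqref{D} and in the definition of $\omega_\pm$. Since $n_\pm^0-\bar\gamma=\pm c\La_\pm^3+O(|\La_\pm|^2)$, this gives
\begin{equation}\label{DC}
\cA_\pm\La_\pm+\cB_\pm P=(0,0,\omega_\pm')+\cN_\pm .
\end{equation}
Here $\omega'_\pm$ consists, up to sign, of the $dt\wedge dx^i\wedge dx^j$ components of $\omega_\pm$. The term $\cN_\pm$ is linear in $\p V_\pm$, with smooth coefficients that vanish at $U=0$.

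\subsection{Alfv\'en waves, fast waves and the null condition}

Lemma \ref{eqs} says that an Alfv\'en family does not interact with itself. The next lemma is the corresponding statement for the fast wave.

\begin{lem}\label{null}
For $r\ge c_2t$, each $Q$ is a finite sum of terms $t^{-1}h(x/t,U)\,\p U\,\tilde ZU$, where $h$ is smooth and $\tilde Z$ is $S$ or one of the $Z$.
\end{lem}

\begin{proof}
For a null covector $\xi\ne0$, let $R(U,\xi)$ be the variation
\[
\dot n_\pm=-\frac{M_\pm\xi}{n_\mp\cdot\xi},\qquad \dot P=1 .
\]
It preserves $n_\pm\cdot n_\pm=-1$ by \eqref{Mxi}. Let $U(s)$ be an integral curve of $R(\cdot,\xi)$ through any given state. The plane wave $U(\xi_\alpha x^\alpha)$ solves \eqref{E}, and it solves \eqref{D} by \eqref{Mxi}. It has $\Box P=0$. It also has $\omega_\pm=0$, since $\dot n_\pm$ lies in the span of $\xi$ and $u$. Hence $Q=0$ for this solution. Thus each $Q$, viewed as a quadratic form in $\p U$, vanishes on $\xi\otimes R(U,\xi)$.

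Now take $\xi=d(t-r)$ and insert $\p=\xi\p_t+\bar\p$ in \eqref{E}. As $n_\mp\cdot\xi>0$, we find that $\p U-\xi\otimes R(U,\xi)\,\p_tP$ is a combination of $\bar\p U$. So $Q$ is a combination of products $\p U\,\bar\p U$, with coefficients smooth in $\hat x$ and $U$. The statement after \eqref{vf} completes the proof.
\end{proof}

\subsection{Some notations and ansatz for the continuity argument}

Fix
\[
\mu=\tfrac58,\qquad \nu=2\mu=\tfrac54,\qquad \kappa=\tfrac1{10},\qquad \ell=8,\qquad k=11,\qquad N=16 .
\]
The weights are
\[
w_\pm=\langle x\pm cte_3\rangle,\qquad w_0=\langle t-r\rangle,\qquad w=\min(w_+,w_-),\qquad d_\pm=\min(w_\pm,w_0).
\]
In $\cC$ all of them are $\ls t$, and $\max(w_+,w_-)\sim t$. In $\Cin$ we have $d_\pm\sim w_\pm$. For $r\ge c_0t$ we have $w_\pm\sim t$ and $d_\pm\sim w_0$.

Mixed norms $L^a_tL^b_x$ are taken over $2\le t\le T$ and abbreviated to $L^aL^b$. Put
\begin{gather*}
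\|f\|_{\cX}=\|f\|_{L^\infty L^2}+\|w^{-\mu}f\|_{L^2L^2},\\
\|f\|_{\cX_\pm}=\|f\|_{L^\infty L^2}+\|w_\mp^{-\mu}f\|_{L^2L^2},\qquad
\|f\|_{\cY_\pm}=\|f\|_{L^\infty L^2}+\|d_\mp^{-\mu}f\|_{L^2L^2}.
\end{gather*}
Both $\cX$ and $\cY_\pm$ dominate $\cX_\pm$. The lower order and top order energies are
\begin{align*}
\cE_k(T)&=\sum_\pm\Big(\nm{d_\pm^\nu|\p V_\pm|_k}_{\cX_\pm}+\nm{d_\pm^{\nu-1}|V_\pm|_k}_{L^\infty L^2}+\nm{w_\pm^\nu|\omega_\pm|_k}_{\cY_\pm}\Big),\\
\cE_N(T)&=\sum_\pm\Big(\nm{t^{-\nu}w_\pm^\nu|\p V_\pm|_N}_{\cX_\pm}+\nm{t^{-\nu}w_\pm^\nu|\omega_\pm|_N}_{\cY_\pm}\Big).
\end{align*}
To treat both at once, we let $m\in\{k,N\}$ and set
\[
\lambda_k=1,\quad \kappa_k=0,\quad W_k^\pm=w_\pm d_\pm^{\nu-1};\qquad
\lambda_N=t^{-\nu},\quad \kappa_N=\kappa,\quad W_N^\pm=t^{-\nu}w_\pm^\nu .
\]
Our ansatz is that the solution is smooth on $[2,T^*]$ and that, for a small $\ep_1\ge\ep$,
\begin{equation}\label{ansatz}
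\cE_m(T)\le\ep_1T^{\kappa_m},\qquad 2\le T\le T^*,\quad m\in\{k,N\}.
\end{equation}
With $\ep_2=\ep+\ep_1^2$, we shall deduce the following three bounds:
\begin{gather}
\nm{|\p P|_N}_{\cX}\ls\ep_2T^\kappa,\qquad \nm{w_0^{\nu-1}|\cZ P|_k}_{\cX}\ls\ep_2,\label{goalP}\\
\nm{\lambda_mw_\pm^\nu|\omega_\pm|_m}_{\cY_\pm}\ls\ep_2T^{\kappa_m},\label{goalw}\\
\cE_m(T)\ls\ep_2T^{\kappa_m}.\label{goalE}
\end{gather}
They are proved in Sections \ref{sec:pres}, \ref{sec:vort} and \ref{sec:els}, respectively.

Assume them for the moment. By Section \ref{sec:loc}, the solution exists on $[2,4]$ and $\cE_m(4)\ls\ep$. Take $\ep_1=C_0\ep$ with $C_0$ large, and then take $\ep$ small. Then \eqref{goalE} improves \eqref{ansatz} by a factor $1/2$. The ansatz also bounds $\|U\|_{C^1}$, by Lemma \ref{sob} below. So the solution is global, and \eqref{ansatz} holds for all $T$.

\section{Preliminary weighted estimates}\label{sec:prel}

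\subsection{Weighted Hardy and div-curl inequalities}

\begin{lem}\label{hardy}
Let $f$ be smooth and supported in $\cC$. At each time,
\begin{align}
\nm{w_\pm^{-1}W_m^\pm|f|_m}_{L^2}&\ls\nm{W_m^\pm|\p f|_m}_{L^2}.\label{H}
\end{align}
If $f$ takes values in $\R^3$, and $W$ is $W_m^\pm$ or $W_m^\pm w_\mp^{-\mu}$, then
\begin{align}
\nm{W|\p f|_m}_{L^2}&\ls\nm{W|\cA_\pm f|_m}_{L^2}.\label{CZ}
\end{align}
\end{lem}

\begin{proof}
By \eqref{equiv}, it suffices to prove \eqref{H} for a single function without vector fields. For $m=N$ it is Hardy's inequality $\|w_\pm^{\nu-1}f\|_{L^2}\ls\|w_\pm^\nu\nabla f\|_{L^2}$. For $m=k$ we integrate $\p_rf$ inward from $r=t$ and use the Cauchy--Schwarz inequality. Since $0<2\nu-2<1$, the integrals of $w_0^{2\nu-2}$ and of $w_0^{2-2\nu}$ over $0<r<t$ have product $\ls t^2$. Hence
\[
\|w_0^{\nu-1}f\|_{L^2(r\ge c_1t)}\ls t\,\|w_0^{\nu-1}\nabla f\|_{L^2(r\ge c_1t)}.
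\]
This is \eqref{H} on $r\ge c_1t$. Hardy's inequality for $(1-\chi)f$ gives the rest.

For \eqref{CZ}, note that $(\dv_c,\curl)$ has injective symbol because $c<1$. So $\nabla f$ is obtained from $(\dv_cf,\curl f)$ by a Fourier multiplier that is smooth and homogeneous of degree zero. Such a multiplier is bounded on $L^2(W^2dx)$ whenever $W^2$ is an $A_2$ weight, with a bound depending only on the $A_2$ constant \cite[Chapter V]{St}.

Our weights $W^2$ are in $A_2$ uniformly in $t$. Indeed, let $\eta>0$ be small. On a ball of radius at most $\eta t$, $W^2$ is comparable to a constant multiple of $\langle{\rm dist}\rangle^s$. The distance is either to one of the points $\pm cte_3$, with $s\in\{0,\frac52,-\frac54\}$, or to the sphere $r=t$, with $s=\frac12$. In each case $|s|$ is less than the codimension, which gives the $A_2$ bound on such balls. For the same reason, up to the factor $\lambda_m$, the averages of $W^2$ and $W^{-2}$ over larger balls are comparable to those of $(t+r)^{s'}$ and $(t+r)^{-s'}$. Here $s'\in\{\frac52,\frac54\}$ is less than $3$.

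The first component of $\cA_\pm f$ then controls $\p_tf$. Thus $\|W\p f\|_{L^2}\ls\|W\cA_\pm f\|_{L^2}$. Finally,
\[
|\cA_\pm\Gamma^If|\ls|\cA_\pm f|_m+\sum_{j(I')<j(I),\ |I'|\le m}|\p\Gamma^{I'}f|,
\]
and \eqref{CZ} follows by induction on $j(I)$.
\end{proof}

\subsection{Weighted Sobolev inequalities}

\begin{lem}\label{sob}
Under \eqref{ansatz} we have, for $s\in\{3,\infty\}$,
\begin{gather}
\nm{d_\pm^\nu|V_\pm|_k}_{L^\infty L^6}\ls\ep_1,\qquad \nm{W_N^\pm|V_\pm|_N}_{L^\infty L^6}\ls\ep_1T^\kappa,\label{S1}\\
d_\pm^\nu\big(|V_\pm|_\ell+|\p V_\pm|_\ell\big)\ls\ep_1,\qquad \nm{d_\pm^\nu|\p V_\pm|_\ell}_{L^\infty L^3}\ls\ep_1,\label{S2}\\
\nm{d_\pm^\nu w_\mp^{-\mu}|\p V_\pm|_\ell}_{L^2L^s}+\nm{w_\pm^\nu d_\mp^{-\mu}|\omega_\pm|_\ell}_{L^2L^s}\ls\ep_1 .\label{S3}
\end{gather}
In $\Cex$ we have
\begin{equation}\label{S4}
|U|_\ell+w_0|\p U|_\ell\ls\ep_1t^{-1}w_0^{1/2-\nu},\qquad |U|_{N-3}+w_0|\p U|_{N-3}\ls\ep_1t^{\kappa-1}w_0^{1/2}.
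\end{equation}
\end{lem}

\begin{proof}
The embedding $\dot H^1\subset L^6$ gives \eqref{S1}; for the second bound we also use \eqref{H}. All the weights vary by a bounded factor on unit balls. So \eqref{S2} and \eqref{S3} follow from the Sobolev inequality on unit balls.

For a point of $\Cex$, consider the shell $\Sigma=\{|r'-r|\le\eta(t-r)\}$ at the same time, with $\eta$ small. On $\Sigma$ we have $\chi=1$, and $w_0$ is essentially constant. The Sobolev inequality in the radial variable and on the sphere, together with \eqref{vf}, gives
\[
|f|\ls t^{-1}w_0^{-1/2}\nm{|f|_3}_{L^2(\Sigma)}.
\]
Since $k=\ell+3$, this proves all of \eqref{S4} except the bound for $|U|_{N-3}$. That bound follows by integrating the one for $|\p U|_{N-3}$ inward from $r=t$.
\end{proof}

\subsection{Weighted estimate of the nonlinear terms}

\begin{lem}\label{nonlin}
Assume \eqref{ansatz}, and let $Q\in\{Q_0,Q_+,Q_-\}$. Then:
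\begin{itemize}
\item[\rm(i)] $\nm{\lambda_mw_\pm^\nu w_\mp^\mu|Q|_m}_{L^2L^2(\Cin)}\ls\ep_1^2T^{\kappa_m}$;
\item[\rm(ii)] $\nm{w_0^\mu|Q|_N}_{L^2(r\ge c_3t)}\ls\ep_1^2t^{\kappa-1}$ at each time $t$;
\item[\rm(iii)] $|Q|_{k+1}\ls\ep_1^2t^{\kappa-3}w_0^{-\nu}$ in $\Cex$;
\item[\rm(iv)] $\nm{W_m^\pm|\cN_\pm|_m}_{\cX_\pm}\ls\ep_1^2T^{\kappa_m}$.
\end{itemize}
\end{lem}

\begin{proof}
When at most $N+1=2\ell+1$ vector fields are distributed over a product, at most one factor receives more than $\ell$ of them. Since $|U|_\ell\ls\ep_1$, we get
\begin{align}
|Q|_m&\ls|\p V_+|_m|\p V_-|_\ell+|\p V_+|_\ell|\p V_-|_m+|U|_m|\p V_+|_\ell|\p V_-|_\ell,\label{Qm}\\
|\cN_\pm|_m&\ls|U|_\ell|\p V_\pm|_m+|U|_m|\p V_\pm|_\ell .\label{Nm}
\end{align}
By \eqref{S1}, $\nm{\lambda_m|U|_m}_{L^\infty L^6}\ls\ep_1T^{\kappa_m}$.

(i) Take the upper sign. Since $\nu=2\mu$, we have $w_+^\nu w_-^\mu=(w_+^\nu w_-^{-\mu})\,w_-^\nu$. With all norms taken on $\Cin$, the three terms of \eqref{Qm} contribute at most
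\begin{gather*}
\nm{\lambda_mw_+^\nu w_-^{-\mu}|\p V_+|_m}_{L^2L^2}\nm{w_-^\nu|\p V_-|_\ell}_{L^\infty L^\infty},\\
\nm{w_+^\nu w_-^{-\mu}|\p V_+|_\ell}_{L^2L^\infty}\nm{\lambda_mw_-^\nu|\p V_-|_m}_{L^\infty L^2},\\
\nm{\lambda_m|U|_m}_{L^\infty L^6}\nm{w_+^\nu w_-^{-\mu}|\p V_+|_\ell}_{L^2L^3}\nm{w_-^\nu|\p V_-|_\ell}_{L^\infty L^\infty}.
\end{gather*}
Each is $\ls\ep_1^2T^{\kappa_m}$ by \eqref{ansatz} and Lemma \ref{sob}.

(ii) In $\Cex$ we have $W_N^\pm\sim1$ and $|\p U|_\ell\ls\ep_1t^{-1}w_0^{-7/4}$. So the first two terms of \eqref{Qm} contribute $\ep_1^2t^{\kappa-1}$. For the third term we use $|U|_N\in L^6$ and
\[
\nm{w_0^\mu|\p U|_\ell^2}_{L^3(r\ge c_3t)}\ls\ep_1^2t^{-4/3}.
\]

(iii) We have $k+2=N-3$, so $|U|_{k+2}\ls1$ in $\Cex$ by \eqref{S4}. Lemma \ref{null} gives
\[
|Q|_{k+1}\ls t^{-1}\big(|U|_\ell|\p U|_{k+1}+|U|_{k+2}|\p U|_\ell\big),
\]
and \eqref{S4} yields the claim.

(iv) The first term of \eqref{Nm} contributes $\ep_1\cE_m$ in $\Cin$, where $W_m^\pm\sim\lambda_mw_\pm^\nu$. For the second term in $\Cin$, we put $\lambda_m|U|_m$ in $L^\infty L^6$ and use the $L^3$ bounds in \eqref{S2} and \eqref{S3}.

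In $\Cex$ we have $w_\mp^{-\mu}\sim t^{-\mu}\in L^2_t$, so only the $L^\infty L^2$ norm needs to be bounded. For $m=N$ we have $W_N^\pm\sim1$, and we use the same H\"older inequalities. For $m=k$ we have $W_k^\pm\sim t\,w_0^{\nu-1}$ and $|U|_\ell+|\p U|_\ell\ls\ep_1/t$. Hence
\[
W_k^\pm|\cN_\pm|_k\ls\ep_1w_0^{\nu-1}\big(|\p U|_k+|U|_k\big),
\]
and the $L^\infty L^2$ norm of the right hand side is $\ls\ep_1\cE_k$.
\end{proof}

\section{Weighted estimate of the pressure}\label{sec:pres}

\subsection{Sources on a dyadic time interval}

Let $\Box^{-1}$ be the forward solution operator, and put $\sigma=w^{-\mu}+t^{-1/2}$.

\begin{lem}\label{wave}
Let $\tau\ge2$, let $F$ be smooth and supported in $\cC\cap\{\tau\le t\le4\tau\}$, and let $\phi=\Box^{-1}F$. Then $\phi=0$ for $t-r>8\tau$, and for $m\le N$,
\begin{equation}\label{LE}
\nm{|\p\phi|_m}_{\cX}+\tau^{-1}\nm{|\cZ\phi|_m}_{\cX}\ls\nm{\sigma^{-1}|F|_m}_{L^2L^2}.
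\end{equation}
\end{lem}

\begin{proof}
The support property is Huygens' principle. Put $\tau_1=8\tau/(1-c_2)$. For $t\ge\tau_1$ we then have $\chi=1$ on the support of $\phi$.

\emph{Step 1: local energy decay around the Alfv\'en packets.} Let $f$ be supported in $\cC\cap\{t\ge\tau\}$, with $\Box f=0$ for $t>\tau_1$. We claim that
\begin{equation}\label{LE0}
\nm{|\p f|+|f|/w}_{\cX}\ls\|\sigma^{-1}\Box f\|_{L^2L^2}.
\end{equation}
We use the Morawetz multiplier $(r+R)^{-1}(x\cdot\nabla f+f)$, $R\ge1$, as in \cite{MS}. It gives a current $J$ with $|J|\ls|\p f|^2+f^2/\langle r\rangle^2$. Up to an error $O(|\Box f|(|\p f|+|f|/\langle r\rangle))$, the divergence of $J$ is
\[
\frac{R\,(f_t^2+f_r^2)}{2(r+R)^2}+\frac{(2r+R)(|\nabla f|^2-f_r^2)}{2(r+R)^2}+\frac{R\,f^2}{r(r+R)^3}.
\]
Multiply by $R^{1-2\mu}$ and sum over dyadic $R$; the coefficients are summable since $\mu>1/2$. The resulting divergence dominates $\langle r\rangle^{-2\mu}(|\p f|^2+f^2/\langle r\rangle^2)$.

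This is a pointwise identity and $\Box$ is Lorentz invariant. So we may use it in the rest frame of either line $x=\mp cte_3$, where $\langle r\rangle$ becomes comparable to $w_\pm$. Integrate both identities over $2\le t\le T$. The boundary terms are bounded by $\|\p f\|^2_{L^\infty L^2}$, by Hardy's inequality. Combining with the usual energy inequality, we get
\[
\nm{|\p f|+|f|/w}_{\cX}^2\ls\iint|\Box f|\,\big(|\p f|+|f|/w\big).
\]
The integrand is supported in $\tau\le t\le\tau_1$. On this interval $\|\sigma\,\cdot\,\|_{L^2L^2}\ls\|\cdot\|_\cX$, and \eqref{LE0} follows.

\emph{Step 2: commutation.} Let $\mathcal T=\{c_1t\le r\le c_2t\}$ and $\mathcal T'=\{c_0t\le r\le c_3t\}$. The commutator $[\Box,\chi Z]$ is a sum of terms $h\p^2$ and $t^{-1}h\p$ with $h$ supported in $\mathcal T$. Hence, for $|I|\le m$,
\begin{equation}\label{comm}
|\Box\Gamma^I\phi|\ls|F|_m+\mathbf 1_{\mathcal T}\sum_{j(I')<j(I),\ |I'|<m}\big(|\p^2\Gamma^{I'}\phi|+t^{-1}|\p\Gamma^{I'}\phi|\big).
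\end{equation}
The right hand side vanishes for $t>\tau_1$.

To bound the second derivatives we use the scaling field, following Klainerman and Sideris \cite{KS}. Eliminating time derivatives by $t\p_t=S-x\cdot\nabla$ gives
\[
\Box f=\Big(\delta^{ij}-\frac{x^ix^j}{t^2}\Big)\p_i\p_jf+O\Big(\frac{|\p Sf|+|\p f|}t\Big),\qquad
|\p^2f|\ls|\nabla^2f|+\frac{|\p Sf|+|\p f|}t .
\]
The spatial operator is uniformly elliptic on $\mathcal T'$. The interior elliptic estimate at scale $t$ gives, at each time,
\[
\|\p^2f\|_{L^2(\mathcal T)}\ls\|\Box f\|_{L^2(\mathcal T')}+t^{-1}\big(\|\p Sf\|_{L^2}+\|\p f\|_{L^2}\big).
\]
On $\mathcal T'$ we have $\sigma\sim t^{-1/2}$. Therefore \eqref{comm} implies
\[
\|\sigma^{-1}\Box\Gamma^I\phi\|_{L^2L^2}\ls\nm{\sigma^{-1}|F|_m}_{L^2L^2}
+\sum_{j(I')<j(I),\ |I'|\le m}\big(\|\sigma^{-1}\Box\Gamma^{I'}\phi\|_{L^2L^2}+\|\p\Gamma^{I'}\phi\|_{L^\infty L^2}\big).
\]
Here we used that $S$ commutes with $\chi Z$, so that it does not change $j(I')$. Induction on $j(I)$ and \eqref{LE0} bound $\nm{|\p\phi|_m+|\phi|/w}_\cX$ by the right hand side of \eqref{LE}.

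\emph{Step 3: the term $\cZ\phi$.} For $t\le\tau_1$ we have $|\cZ\phi|_m\ls\tau(|\p\phi|_m+|\phi|/w)$, so Step 2 applies. For $t\ge\tau_1$ we have $\Gamma^I\phi=D^I\phi$, and these are free waves. For a free wave $f$ in three dimensions, the conformal energy is conserved and comparable to $\|\cZ f\|_{L^2}^2$ \cite[Section 6.3]{Ho}. This gives the $L^\infty L^2$ bound for $t\ge\tau_1$. The weighted $L^2L^2$ bound follows, because $w^{-\mu}\sim t^{-\mu}$ on the support.
\end{proof}

\subsection{Proof of the pressure estimate}

Let $\psi(t)$ be smooth, with $\psi=0$ for $t\le2$ and $\psi=1$ for $t\ge4$. For $\tau=2,4,8,\dots$ put $\psi_\tau(t)=\psi(2t/\tau)-\psi(t/\tau)$. Then $\psi_\tau$ is supported in $[\tau,4\tau]$, and $\sum_\tau\psi_\tau=\psi$. We write
\[
P=(1-\psi)P+\Box^{-1}\big([\Box,\psi]P\big)+\sum_\tau\Box^{-1}(\psi_\tau Q_0).
\]
By the local theory and Lemma \ref{wave}, the first two terms are $O(\ep)$ in both norms of \eqref{goalP}. We shall also use
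\begin{equation}\label{mix}
\sigma^{-1}\le\min(w^\mu,t^{1/2}),\qquad t^\nu w^\mu\ls w_+^\nu w_-^\mu+w_-^\nu w_+^\mu .
\end{equation}

\emph{Top order.} Apply Lemma \ref{nonlin}(i) on the time interval $[2,\min(T,4\tau)]$, together with Lemma \ref{nonlin}(ii) and \eqref{mix}. This gives
\[
\nm{\sigma^{-1}|\psi_\tau Q_0|_N}_{L^2L^2}\ls\ep_1^2\tau^\kappa .
\]
We use Lemma \ref{wave} and sum over $\tau\le T$. This proves the first bound in \eqref{goalP}.

\emph{Lower order, interior source.} Let $\chi_{\rm e}$ be a smooth function of $r/t$, equal to $0$ for $r\le c_3t$ and to $1$ for $r\ge c_4t$. Put
\[
P_\tau=\Box^{-1}\big(\psi_\tau(1-\chi_{\rm e})Q_0\big),\qquad
s_\tau=\nm{t^\nu w^\mu|Q_0|_k}_{L^2L^2(\Cin\cap\{\tau\le t\le4\tau\})}.
\]
By Lemma \ref{nonlin}(i) and \eqref{mix}, $\sum_\tau s_\tau^2\ls\ep_1^4$. By Lemma \ref{wave}, $\nm{|\cZ P_\tau|_k}_\cX\ls\tau^{1-\nu}s_\tau$, and $P_\tau$ is supported in $w_0\ls\tau$. Decompose into the dyadic regions $w_0\sim R$. Since $\nu>1$, Young's inequality gives
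\[
\Big\|w_0^{\nu-1}\sum_\tau|\cZ P_\tau|_k\Big\|_\cX^2\ls\sum_R\Big(\sum_{\tau\gtrsim R}(R/\tau)^{\nu-1}s_\tau\Big)^2\ls\ep_1^4 .
\]

\emph{Lower order, exterior source.} Let $P_{\rm e}=\Box^{-1}(\psi\chi_{\rm e}Q_0)$. Since $\chi=1$ on $\Cex$, Lemma \ref{nonlin}(iii) gives
\[
|\Box D^IP_{\rm e}|\ls\ep_1^2t^{\kappa-3}w_0^{-\nu}\mathbf 1_{\Cex},\qquad |I|\le k+1 .
\]
The fundamental solution is positive, so we may compare with the radial solution, as in John \cite{Jo}. In the variables $y=t'+r'$ and $y'=t'-r'$ of the source point, this gives for $t-r\ge1$
\[
|D^IP_{\rm e}|\ls\frac{\ep_1^2}r\int_{t-r}^{t+r}y^{\kappa-2}\,dy\int_1^\infty(y')^{-\nu}\,dy'\ls\ep_1^2\,t^{-1}w_0^{\kappa-1}.
\]
Thus $w_0^{\nu-1}|\cZ P_{\rm e}|_k\ls\ep_1^2t^{-1}w_0^{-13/20}$. The $L^2$ norm of this function is $\ls\ep_1^2$. After multiplication by $w^{-\mu}$, its $L^2$ norm is $\ls\ep_1^2t^{-5/8}$ on $\Cex$ and $\ls\ep_1^2t^{-31/40}$ on $\Cin$. Both are square integrable in time. This completes the proof of \eqref{goalP}.

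\section{Weighted energy estimate of the vorticities}\label{sec:vort}

We treat $\omega=\omega_+$; the other sign is symmetric. Write $L=L_+=\p_t+v\cdot\nabla$, where $v=-ce_3+a_+$. By \eqref{S2}, for small $\ep_1$,
\begin{equation}\label{vbound}
|a_+|+|\dv v|\ls\ep_1d_-^{-2\mu},\qquad |v|\le c_0,\qquad v^3\le0 .
\end{equation}

\emph{Commutation.} Put
\[
G_m=|Q_+|_m+|V_-|_\ell|\omega|_m+|V_-|_m|\omega|_\ell .
\]
The field $S$ commutes with $\p_t-c\p_3$ up to a multiple of that operator. The commutator of $Z$ with $\p_t-c\p_3$ is a constant vector field. Hence, for $|I|\le m$ and $j=j(I)$, the Leibniz rule and \eqref{equiv} give
\[
\chi^j|LD^I\omega|\ls G_m+\sum_{j(I')<j,\ |I'|<m}\chi^j|\p D^{I'}\omega| .
\]
To treat the sum we use the identity
\[
(L^\beta x_\beta)\,\p_\alpha=x_\alpha L+L^\beta Z_{\beta\alpha},\qquad |L^\beta x_\beta|=|t-v\cdot x|\ge(1-c_0)t .
\]
It gives $|\p f|\ls|Lf|+t^{-1}\sum|Zf|$. The sum is present only when $j\ge1$, so it is supported in $r>c_1t$. Also $ZD^{I'}$ contains at most $j$ Lorentz fields. By induction on $j$,
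\begin{equation}\label{Tcomm}
\chi^j|LD^I\omega|\ls G_m+t^{-1}\mathbf 1_{r>c_1t}|\omega|_m .
\end{equation}

\emph{The ghost weight.} Let $\vartheta(s)=\int_0^s\langle s'\rangle^{-2\mu}ds'$, which is bounded. For a large constant $A$ put
\[
\Phi=\lambda_m^2w_+^{2\nu}\exp\Big\{\vartheta(x^3-ct)+\vartheta(r-t)+A\max(r/t-c_1,0)\Big\}.
\]
By \eqref{vbound}, $L(x^3-ct)\le-c$ and $L(r-t)\le c_0-1$. For $r>c_1t$ we have $L(r/t)\le(c_0-c_1)/t$, and in particular $L\chi\le0$. Moreover $|Lw_+|\le|a_+|$, $L\lambda_m\le0$ and $\langle x^3-ct\rangle\le w_-$. So for small $\ep_1$ there is $\delta>0$, independent of $A$, such that
\[
L\Phi+\Phi\dv v\le-\delta\,\Phi\big(d_-^{-2\mu}+A\,t^{-1}\mathbf 1_{r>c_1t}\big).
\]
Let $f^2=\sum_{|I|\le m}\chi^{2j(I)}|D^I\omega|^2$, so that $f\sim|\omega|_m$. From \eqref{Tcomm} and $L\chi\le0$ we get
\[
\frac d{dt}\int\Phi f^2+\delta\int\Phi\big(d_-^{-2\mu}+A\,t^{-1}\mathbf 1_{r>c_1t}\big)f^2
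\le C\int\Phi\big(G_mf+t^{-1}\mathbf 1_{r>c_1t}f^2\big).
\]
Fix $A=C/\delta$. Integration in time and the Cauchy--Schwarz inequality give
\begin{equation}\label{Ten}
\nm{\lambda_mw_+^\nu|\omega|_m}_{\cY_+}\ls\ep+\nm{\lambda_mw_+^\nu d_-^\mu G_m}_{L^2L^2}.
\end{equation}

\emph{The source.} Since $d_-^\mu=d_-^\nu d_-^{-\mu}$, the last two terms of $G_m$ contribute at most
\[
\nm{d_-^\nu|V_-|_\ell}_{L^\infty L^\infty}\nm{\lambda_mw_+^\nu d_-^{-\mu}|\omega|_m}_{L^2L^2}
+\nm{\lambda_md_-^\nu|V_-|_m}_{L^\infty L^6}\nm{w_+^\nu d_-^{-\mu}|\omega|_\ell}_{L^2L^3}.
\]
This is $\ls\ep_1^2T^{\kappa_m}$ by Lemma \ref{sob}. In $\Cin$ the term $Q_+$ is bounded by Lemma \ref{nonlin}(i). In $\Cex$ we have $w_+^\nu d_-^\mu\sim t^\nu w_0^\mu$. For $m=N$, Lemma \ref{nonlin}(ii) gives $\ep_1^2\|t^{\kappa-1}\|_{L^2_t}\ls\ep_1^2$. For $m=k$, Lemma \ref{nonlin}(iii) gives
\[
\ep_1^2\nm{t^{\nu+\kappa-3}w_0^{-\mu}}_{L^2L^2(\Cex)}\ls\ep_1^2\|t^{-13/20}\|_{L^2_t}\ls\ep_1^2 .
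\]
Inserting these bounds in \eqref{Ten} proves \eqref{goalw}.

\section{Weighted estimate for the Els\"asser variables}\label{sec:els}

\subsection{Closing the energy estimate}

\emph{Top order.} We apply \eqref{CZ} to \eqref{DC} at each time. Since $W_N^\pm\ls1$ in $\cC$, the bounds \eqref{goalP}, \eqref{goalw} and Lemma \ref{nonlin}(iv) give
\[
\nm{W_N^\pm|\p\La_\pm|_N}_{\cX_\pm}\ls\nm{W_N^\pm\big(|\omega_\pm|_N+|\p P|_N+|\cN_\pm|_N\big)}_{\cX_\pm}\ls\ep_2T^\kappa .
\]
This proves \eqref{goalE} for $m=N$.

\emph{Lower order.} Near the light cone $W_k^\pm$ is larger than $d_\pm^\nu$, and $W_k^\pm\p P$ is not controlled. We therefore subtract the radiative part of $\La_\pm$ and set
\[
\tilde\La_\pm=\La_\pm-\chi R_\pm P,\qquad R_\pm=\frac{\bar\gamma\,\hat x}{1\pm c\hat x^3}.
\]
At $\xi=(1,-\hat x)$ the symbols of $\cA_\pm$ and $\cB_\pm$ satisfy $\cA_\pm(\xi)R_\pm+\cB_\pm(\xi)=0$. Indeed, the curl component vanishes because $R_\pm$ is parallel to $\hat x$, and the other two components are
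\[
(1\pm c\hat x^3)R_\pm-\bar\gamma\hat x=0,\qquad
-\bar\gamma\,\frac{1-c^2(\hat x^3)^2}{1\pm c\hat x^3}+\bar\gamma(1\mp c\hat x^3)=0 .
\]
So $\cA_\pm(\chi R_\pm P)+\cB_\pm P$ is a combination of $(1-\chi)\p P$, $\chi\bar\p P$ and $t^{-1}P$, with coefficients $h$. By \eqref{DC} and the statement after \eqref{vf},
\[
|\cA_\pm\tilde\La_\pm|_k\ls|\omega_\pm|_k+|\cN_\pm|_k+t^{-1}|\cZ P|_k .
\]
In $\cC$ we have $W_k^\pm\le w_\pm^\nu$ and $t^{-1}W_k^\pm\ls w_0^{\nu-1}$. Hence \eqref{CZ}, \eqref{goalP}, \eqref{goalw} and Lemma \ref{nonlin}(iv) give
\[
\nm{W_k^\pm|\p\tilde\La_\pm|_k}_{\cX_\pm}\ls\ep_2 .
\]
By \eqref{H}, also $\nm{d_\pm^{\nu-1}|\tilde\La_\pm|_k}_{L^\infty L^2}\ls\ep_2$. Finally, \eqref{vf} gives
\[
d_\pm^\nu|\p V_\pm|_k\ls W_k^\pm|\p\tilde\La_\pm|_k+w_0^{\nu-1}|\cZ P|_k,\qquad
d_\pm^{\nu-1}|V_\pm|_k\ls d_\pm^{\nu-1}|\tilde\La_\pm|_k+w_0^{\nu-1}|\cZ P|_k .
\]
Together with \eqref{goalP} and \eqref{goalw}, this proves \eqref{goalE} for $m=k$.

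\subsection{Asymptotic behavior}

The solution is now global, and \eqref{ansatz} holds with $\ep_1=C_0\ep$. The bound for $\cE_k$ contains the $H^{12}$ estimate. In $\Cex$, \eqref{decay} follows from \eqref{S4}. In $\Cin$ it follows from \eqref{S2}, used with both signs for $P$.

Let $\eta=\min(c,c_4-c)$ and $y=x+cte_3$. In the part of $\cC$ where $|y|\le\eta t$ we have $d_-\sim t$. By \eqref{E}, $(\p_t-c\p_3)\La_++a_+\cdot\nabla\La_+$ is a combination of $\p P$. So \eqref{S2} gives, for $|\alpha|\le7$ and $|y|\le\eta t$,
\[
|(\p_t-c\p_3)\p^\alpha\La_+|\ls|V_-|_\ell+|\p V_-|_\ell\ls\ep\,t^{-5/4}.
\]
Hence $\La_+(t,y-cte_3)$ converges in $C^7_{\rm loc}$ to some $\La_+^\infty(y)$, with error $O(\ep t^{-1/4})$ on $|y|\le\eta t$. By \eqref{decay}, $|\nabla^\alpha\La_+^\infty|\ls\ep\langle y\rangle^{-5/4}$. For $|y|\ge\eta t$ both terms in \eqref{scat} are $O(\ep/t)$. This proves \eqref{scat} for $\La_+$.

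The translates $U(t+s,x-cse_3)$ solve \eqref{E}--\eqref{D}. As $s\to\infty$ they converge in $C^1_{\rm loc}(\R^{1+3})$ to $(\La_+^\infty(x+cte_3),0,0)$, which is therefore a solution. The other sign is symmetric. To finish the proof of Theorem \ref{main}, it remains to supply the local theory.

\section{Local solutions}\label{sec:loc}

Symmetrizations of \eqref{MHD} are known \cite{An,FT}. As \eqref{EOS} is the limiting case of luminal sound speed, we give a direct argument.

Consider the seven equations \eqref{E} and the sum of the two equations \eqref{D}; recall that $E_\pm\perp n_\pm$. Pair them with a variation $(\dot n_+,\dot n_-,\dot P)$, where $\dot n_\pm\perp n_\pm$. This gives a symmetric system for $U$. Its symbol at a covector $\xi$ is the quadratic form
\[
\sum_\pm\Big\{(n_\mp\cdot\xi)\,\dot n_\pm\cdot\dot n_\pm+2\dot P\,\dot n_\pm\cdot M_\pm\xi+\gamma^2(n_\pm\cdot\xi)\dot P^2\Big\}.
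\]
The metric is positive definite on $n_\pm^\perp$, and $M_\pm\xi\in n_\pm^\perp$. Suppose that $n_\pm\cdot\xi>0$. By \eqref{Mxi}, the form is positive definite if $\xi$ is timelike and nonnegative if $\xi$ is null. Thus the system is symmetric hyperbolic, with propagation speed at most one.

The standard theory \cite[Chapter 2]{Ma} now gives a unique smooth local solution. It is supported in $\cC$, and it continues as long as $\|U\|_{C^1}$ stays bounded. For small $\ep$ it exists on $[2,4]$ and satisfies $\sum_{j\le17}\|\p_t^jU\|_{H^{17-j}}\ls\ep$ there.

It remains to recover the two equations \eqref{D} separately. We have $E_\pm=0$ and $K_-=-K_+$. Subtracting the two identities \eqref{split} gives
\[
\p_\beta(u^\alpha b^\beta-b^\alpha u^\beta)=H\gamma^{-1}K_+u^\alpha .
\]
The left hand side is divergence free, by antisymmetry. Hence $\p_\alpha(H\gamma^{-1}K_+u^\alpha)=0$, which is a homogeneous transport equation for $K_+$. At $t=2$ the component $\alpha=0$ reads $H\gamma^{-1}K_+u^0=\dv B_0=0$. Therefore $K_\pm=0$ for all time, and $U$ solves \eqref{MHD}--\eqref{EOS}. Conversely, every smooth solution of \eqref{MHD}--\eqref{EOS} solves the symmetric system, so uniqueness follows. The proof of Theorem \ref{main} is complete.

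\end{document}
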